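\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}\newcommand{\ga}{\gamma}\newcommand{\al}{\alpha}
\newcommand{\ii}{\mathrm i}\newcommand{\ls}{\lesssim}\newcommand{\vs}{\varsigma}
\newcommand{\bW}{\mathbf W}\newcommand{\bb}{\mathbf b}\newcommand{\bn}{\mathbf n}
\newcommand{\bI}{\mathbf I}\newcommand{\bO}{\mathbf O}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
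\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fs}{\mathfrak s}
\newcommand{\fe}{\mathfrak e}\newcommand{\fr}{\mathfrak r}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Kinetic limit for a chain of weakly anharmonic oscillators\\
with a point Langevin thermostat}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear phonon Boltzmann equation, together with its boundary
condition, for a pinned chain of planar oscillators whose only noise is a Langevin
thermostat at the origin. The anharmonicity is a weak on-site anisotropy of high but
fixed order. The limit is a law of large numbers, valid as long as the kinetic
solution stays bounded. In general the boundary condition is not that of the harmonic
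chain: collisions carry the coherence created by the thermostat back to it, which
produces an interference term governed by a second kinetic equation.
\end{abstract}

\section{Introduction}

On the scale of the mean free path, the energy of a weakly anharmonic crystal is
expected to follow the phonon Boltzmann equation \cite{Sp}. To describe heat
conduction this equation needs a boundary condition at each heat bath. Komorowski,
Olla, Ryzhik and Spohn \cite{KORS} asked which condition a Langevin thermostat imposes
on a nonlinear lattice. They answered the question for the harmonic chain, where there
are no collisions. If $W(t,x,k)$ is the energy density of phonons with wave number $k$,
then for $k>0$
\begin{equation}\label{kors}
W(t,0^+,k)=p_-(k)W(t,0^+,-k)+p_+(k)W(t,0^-,k)+\fg(k)T .
\end{equation}
Here $T$ is the temperature, and $p_-,p_+,\fg$ are the probabilities of reflection,
transmission and absorption. They expected \eqref{kors} to remain true when the bulk
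is weakly nonlinear.

In this paper we treat the nonlinear problem. The chain is Hamiltonian away from the
origin and its displacements are planar. It carries an on-site potential $\la V$, where
$V$ has the symmetry of a regular $m$-gon and zero mean on circles, and $m$ is large but
fixed. The initial state may be far from equilibrium. We prove that on space and time
scales $\la^{-2}$ the Wigner distribution converges to a solution of the nonlinear,
spatially inhomogeneous phonon Boltzmann equation, with the boundary condition
\begin{equation}\label{newbc}
W(t,0^+,k)=p_-(k)W(t,0^+,-k)+p_+(k)W(t,0^-,k)+\fg(k)\big[T-\re Y(t,0,-k)\big].
\end{equation}
The function $Y(t,x,k)$ is the correlation between the waves at the mirror points $x$ and
$-x$. It solves a nonlinear kinetic equation of its own.

The last term has a simple origin. The thermostat emits the same wave to the left and to
the right. In a harmonic chain these waves never meet again. In an anharmonic chain they
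undergo correlated collisions at mirror points, and the products return to the origin,
where they interfere. We show that the term is nonzero even for a translation invariant
chain started at a uniform temperature below $T$. So \eqref{kors} is false in general.
It does hold when the potentials on the two half-lines have no angular harmonic in common.

The main difficulty is to propagate chaos up to time $\la^{-2}$, where the obvious
bound on the linearized flow is $e^{C/\la}$. We do not expand in Feynman diagrams.
The symmetry of $V$ allows about $m/4$ successive Gaussian integrations by parts in any
correlation between the present force and the past. If the linearized flow is under
control, each of them gains a small power of $\la$, and the force behaves like a
martingale increment. This property in turn bounds the linearized flow, and a continuity
argument closes the loop.

The hypotheses are restrictive. The lower bound on $m$ is an absolute constant, but a
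very large one. The potential is bounded, the harmonic part is pinned and of nearest
neighbor type, and the initial data are Gaussian. The cubic and quartic chains, including
the FPUT chain, are not covered.

Earlier derivations of thermal boundary conditions for phonons concern harmonic chains,
with a bulk noise \cite{KO,KO3} in the spirit of \cite{BOS} or with other thermostats
\cite{KO2}, and lead to linear equations. For nonlinear waves without boundaries,
Lukkarinen and Spohn \cite{LS} treated equilibrium time correlations. Deng and Hani
\cite{DH1,DH2} derived the homogeneous kinetic equation from the cubic Schr\"odinger
equation in dimension $d\ge3$, over its whole lifespan. Inhomogeneous equations were
obtained below the kinetic time \cite{ACG}, with a bulk noise \cite{HRST}, and for a Wick
ordered model \cite{HSZ}. For anharmonic chains the results known to us stop before the
kinetic time, see \cite{VW} and the review \cite{GLM}.
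Several of our tools are borrowed. The integration by parts is that of the
Malliavin--Stein method \cite{NP}. Black, Drogin and Hern\'andez \cite{BDH} replaced
diagrams by Gaussian concentration and random matrix bounds in the linear Anderson
model. The $2$-variation norm is used as in \cite{HHK}, and the way we bound a random
tensor by squaring it comes from \cite{HSS}.

\section{The dynamics and the main results}

\subsection*{The infinite chain of anharmonic oscillators}

The particle $x\in\Z$ has position $q_x\in\R^2$ and momentum $p_x\in\R^2$. Fix
$\om_0,\ga>0$ and $T\ge0$. With $\Delta$ the lattice Laplacian and $w$ a planar Wiener
process,
\begin{equation}\label{sde}
\dot q_x=p_x,\qquad
dp_x=\big((\Delta-\om_0^2)q_x-\la\nabla V_x(q_x)\big)dt
+\delta_{0,x}\big(-\ga p_0\,dt+\sqrt{2\ga T}\,dw\big).
\end{equation}
Here $V_x=V_+$ for $x\ge0$ and $V_x=V_-$ for $x<0$. The main case is $V_+=V_-$.

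\medskip\noindent
{\bf Assumption (V$_m$).} \emph{The functions $V_\pm\in\mathcal S(\R^2)$ are real and
invariant under the rotation by $2\pi/m$ and under $(q^1,q^2)\mapsto(q^1,-q^2)$. They have
zero mean on each circle centered at $0$.}
\medskip

An example is $e^{-|q|^2}\re(q^1+\ii q^2)^m$. We put $\eps=\la^2$. Let $\T=\R/2\pi\Z$, with
$dk$ of total mass one. The dispersion relation and the group velocity are
$\om(k)=(\om_0^2+2-2\cos k)^{1/2}$ and $v=\om'$. For this chain the coefficients of
\cite{KORS} are $p_-=S_{++}^2$, $p_+=S_{+-}^2$ and $\fg$, where
\begin{equation}\label{S}
S=\frac1{\ga+2|v|}\begin{pmatrix}-\ga&2|v|\\2|v|&-\ga\end{pmatrix},\qquad
\fg=\frac{4\ga|v|}{(\ga+2|v|)^2},\qquad
I-S^2=\fg\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\end{equation}

\subsubsection*{The initial conditions and the Wigner distribution}

The wave function is $\psi=(\om_0^2-\Delta)^{1/2}q+\ii p$, with values in $\C^2$. Let
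$W_0\ge0$ be a function on $\R\times\T$ that is bounded with all its derivatives. The two
components of $\psi(0)$ are independent of each other and of $w$. Each is a centered
Gaussian field with $\E[\psi^\al_x\psi^\al_{x'}]=0$ and
$\E[\psi^\al_x\bar\psi^\al_{x'}]=2\mathcal W_\eps(x,x')$. We assume that $\mathcal W_\eps$
differs by $O(\eps^{1/2})$, in operator norm on $\ell^2$, from the kernel
$\int W_0(\eps x,k)e^{\ii k(x-x')}dk$. The harmonic Gibbs state at temperature $T_0$
corresponds to $W_0\equiv T_0$.

The Wigner distribution, which we do not average, acts on
$\varphi\in C_c^\infty(\R\times\T)$ by
\[
\ip{\varphi,W_\eps(t)}=\frac\eps4\sum_{x,x'}\psi_x(t/\eps)\cdot\bar\psi_{x'}(t/\eps)
\int_\T e^{-\ii k(x-x')}\varphi\Big(\eps\frac{x+x'}2,k\Big)dk .
\]

\subsubsection*{The kinetic system}

Fold the line at the origin and label the two sides by $i,j\in\{+,-\}$. The unknown is the
nonnegative Hermitian matrix
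\[
\bW(t,x,k)=\begin{pmatrix}W(t,x,k)&Y(t,x,k)\\ \bar Y(t,x,k)&W(t,-x,-k)\end{pmatrix},\qquad x>0 .
\]
For $z=(z_0,z_1)\in\R\times\Z$ let $E_z(k)=e^{\ii(\om(k)z_0-kz_1)}$, and let $dz$ be the
product of Lebesgue and counting measure. The free response function, the local covariances
and the local variances are
\[
G_0(z)=\im\int_\T\frac{E_z}\om\,dk,\qquad
c_{ij}(z)=\re\int_\T\frac{\bW_{ij}\bar E_z}{\om^2}\,dk,\qquad \si_i=c_{ii}(0).
\]
Let $\cK_{ij}(\si,\si',c)=\E[V_i(X)V_j(X')]$, where $X,X'\in\R^2$ are centered and jointly
Gaussian, with covariances $\si I$, $\si'I$ and cross covariance $cI$. With $\cK_{ij}$ evaluated
at $(\si_i,\si_j,c_{ij}(z))$, define
\begin{equation}\label{ns}
\fn_{ij}(z)=\tfrac12\partial_c\cK_{ij},\qquad
\fs_i(dz)=\tfrac12 1_{z_0>0}\,G_0\,\partial_c^2\cK_{ii}\,dz
+\Big(\int_{z_0>0}G_0\,\partial_\si\partial_c\cK_{ii}\,dz\Big)\delta_0(dz),
\end{equation}
\begin{equation}\label{nb}
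\bn_{ij}(k)=\frac12\int\fn_{ij}(z)E_z(k)\,dz,\qquad
\bb_{ij}(k)=\delta_{ij}\,\frac{\ii}{2\om(k)}\int E_z(k)\,\fs_i(dz).
\end{equation}
The kinetic system is
\begin{equation}\label{kin}
\begin{aligned}
&\partial_t\bW+v\,\partial_x\bW=\bb\bW+\bW\bb^*+\bn,\qquad x>0,\\
&\bW(t,0,k)=S\,\bW(t,0,-k)\,S+T(I-S^2),\qquad 0<k<\pi,\\
&\bW(0,x,k)=\bW_0(x,k):=\operatorname{diag}\big(W_0(x,k),W_0(-x,-k)\big).
\end{aligned}
\end{equation}
A \emph{solution} is a bounded, measurable $\bW\ge0$ that satisfies \eqref{kin} integrated
along characteristics. In Section~\ref{s:kin} we show that the integrals above converge
absolutely and that solutions are unique. We also show that a solution exists on some interval
$[0,\tau]$, and that $\tau$ is as large as we wish if $W_0$ is uniformly close to $T$.

\subsection*{The main results}

\begin{thm}\label{main}
There is an absolute constant $m_0$ with the following property. Assume {\rm(V$_m$)} with
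$m\ge m_0$, and let $\bW$ be a solution of \eqref{kin} on $[0,\tau]$. Then for every
$t\in[0,\tau]$ and $\varphi\in C_c^\infty(\R\times\T)$,
\begin{equation}\label{lln}
\lim_{\eps\to0}\E\Big|\ip{\varphi,W_\eps(t)}-\int_{\R\times\T}\varphi(x,k)W(t,x,k)\,dx\,dk\Big|^2=0 .
\end{equation}
Moreover, for $0<t<\tau$, $x>0$, $z\in\R\times\Z$ and $i,j\in\{+,-\}$, with
$x_\eps=\lfloor x/\eps\rfloor$,
\begin{equation}\label{covlim}
\lim_{\eps\to0}\tfrac12\E\big[q_{i(x_\eps+z_1)}(t/\eps+z_0)\cdot q_{jx_\eps}(t/\eps)\big]=c_{ij}(t,x;z).
\end{equation}
\end{thm}

The diagonal of \eqref{kin} is the phonon Boltzmann equation
$\partial_tW+v\partial_xW=\mathcal Q(W)$ for $x\neq0$. To see its usual form, expand
$\cK_{ii}(\si,\si,c)=\sum_{n\ge m}a_n(\si)c^n$, where $a_n=|\E\nabla^nV_i(X)|^2/n!$, and write
the $z$ integrals as delta functions. With $\om_l=\om(k_l)$ and $W_l=W(k_l)$, $1\le l<n$,
\[
\mathcal Q(W)=\frac\pi2\sum_{n\ge m}na_n(\si)\sum_{s_l=\pm}\int
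\delta\Big(\om+\sum s_l\om_l\Big)\delta\Big(k+\sum s_lk_l\Big)
\Big(1+\frac W\om\sum\frac{s_l\om_l}{W_l}\Big)\prod_{l}\frac{W_l\,dk_l}{2\om_l^2}.
\]
This is the sum of the $n$-phonon collision operators. By \eqref{S}, the $++$ entry of the
boundary condition is \eqref{newbc}. The next result shows that its last term cannot be dropped.

\begin{thm}\label{bc}
Assume the hypotheses of Theorem~\ref{main}.

{\rm(a)} If the angular Fourier series of $V_+$ and $V_-$ have no harmonic in common, for
instance if $V_-=0$, then $Y(t,0,-k)=0$ for $0<k<\pi$. Thus \eqref{kors} holds.

{\rm(b)} If $V_+=V_-\ne0$ and $W_0\equiv T_0<T$, then $Y(t,0,-k)>0$ for all small $t>0$ and
all $0<k<\pi$. Thus \eqref{kors} fails.
\end{thm}

Section~\ref{s:int} rewrites the dynamics in the interaction picture. Section~\ref{s:eff}
introduces an effective linear dynamics and reduces Theorem~\ref{main} to four lemmas.
The scattering at the thermostat is computed in Section~\ref{s:scat}. The decorrelation estimate
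of Section~\ref{s:chaos} is applied to the linearized flow in Section~\ref{s:stab} and to the
collision terms in Section~\ref{s:coll}. Section~\ref{s:end} finishes the proof of
Theorem~\ref{main}. Section~\ref{s:kin} studies \eqref{kin} and proves Theorem~\ref{bc}.

The constants in $\ls$ may depend on the data, on $\bW$, and on the orders of derivatives and
moments. They do not depend on $\eps$, which is always small. We write $V$ for $V_x$ when the
site is clear.

\section{The interaction picture}\label{s:int}

We write $y=(t,x)$ and $y'=(t',x')$ for microscopic points, and $q(y)=q_x(t)$. The zeros of
$v$ and of $v'$ are simple, and $|v|\le1$. The van der Corput lemma and the $TT^*$ argument give
\begin{equation}\label{vdc}
\Big|\int_\T gE_z\,dk\Big|\ls\|g\|_{BV}(1+|z|)^{-1/3},\qquad
\Big\|\int_\T gE_z\,dk\Big\|_{L^8(dz)}\ls\|g\|_{L^2}.
\end{equation}

Consider the real Hilbert space
\[
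\cH=L^2((0,\pi),dk;\C^3)\oplus L^2((0,\infty)\setminus\om(\T),dw;\C),\qquad
\ip{h,h'}=\re\int\bar h\cdot h'.
\]
The three components stand for the two half-lines and the bath. Define the $3\times2$ isometries
$\bI$ (incoming) and $\bO$ (outgoing) by
\[
\bI=\begin{pmatrix}I\\0\ \ 0\end{pmatrix},\qquad
\bO(k)=\begin{pmatrix}S\\ \sqrt\fg\ \sqrt\fg\end{pmatrix},\qquad\text{so that }\bI^*\bO=S .
\]
Let $\mathbf e_\pm$ be the standard basis of $\C^2$. For $w\notin\om(\T)$ let $\zeta\in(-1,1)$ solve
$\zeta+\zeta^{-1}=\om_0^2+2-w^2$. For $y=(t,x)$ with $x\ge0$, put $y^i=(t,ix)$ and
\begin{equation}\label{ey}
e_{y^i}=\frac{E_y(k)\bO\mathbf e_i+E_y(-k)\bI\mathbf e_i}{\om(k)}\ \oplus\
\sqrt{\frac{2\ga}\pi}\,\frac{e^{\ii wt}\zeta^x}{|\zeta^{-1}-\zeta-\ii\ga w|}.
\end{equation}
The two definitions agree at $x=0$. Let $f_y=\partial_te_y$. A superscript $o$ denotes the second,
evanescent, component. For a right-continuous path $h$, let $\|h\|_\cV$ be the sum of its supremum
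norm and its $2$-variation $\sup(\sum\|h(t_{n+1})-h(t_n)\|^2)^{1/2}$. For paths of operators
we use the operator norm in this definition.

\begin{lemma}\label{lin}
The scalar products of $e_y,f_y$ are the covariances of $q^1(y),p^1(y)$ for the stationary
solution of \eqref{sde} with $\la=0$, $T=1$ and Gibbs initial law. For $t>t'$, the responses
of $q(y)$ and $p(y)$ to a unit impulse at $y'$ are $G(y,y'):=\ip{e_y,f_{y'}}$ and
$\ip{f_y,f_{y'}}$. Both are $O(e^{(c_0-1)(t-t')-2|x-x'|})$ for some $c_0\ge2$. For
$\phi,\phi'\in\{e,f\}$,
\begin{gather}
\sum_x\ip{h,\phi_y}^2\ls\|h\|^2,\qquad |\ip{\phi_y,\phi'_{y'}}|\ls(1+|t-t'|)^{-1/3},\qquad
\|\ip{h(t),\phi_y}\|_{L^8(dy)}\ls\|h\|_\cV,\label{disp}\\
\|\phi^o_y\|\ls(1+|x|)^{-1},\qquad
|\ip{\phi^o_y,\phi'^o_{y'}}|\ls(1+|t-t'|+|x|+|x'|)^{-1}.\label{evan}
\end{gather}
\end{lemma}

\begin{proof}
In the Gibbs state each momentum has variance one and is independent of the other coordinates.
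So the responses equal the stationary covariances with $p(y')$. Consequently
\[
\E[q^1(y)q^1(y')]=\frac2\pi\int_0^\infty\im\hat G(w;x,x')\cos(w(t-t'))\frac{dw}w,
\]
where $\hat G$ is the boundary value of $(\om_0^2-\Delta-w^2-\ii\ga w\delta_0)^{-1}$ from the upper
half-plane. For $w=\om(k)$, the formula for a rank one perturbation gives
\[
\hat G=\frac{\ii}{2\sin k}\big(e^{\ii k|x-x'|}+S_{++}e^{\ii k(|x|+|x'|)}\big).
\]
Outside the band it gives $\im\hat G=\ga w\zeta^{|x|+|x'|}|\zeta^{-1}-\zeta-\ii\ga w|^{-2}$.
These expressions match \eqref{ey}.

The exponential bound holds because the drift is bounded and of nearest neighbor type. The equal
time Gram matrices are $(\om_0^2-\Delta)^{-1}$ and $I$, which gives the first bound in \eqref{disp}.
The evanescent scalar products are Fourier integrals of $\zeta^{|x|+|x'|}$ times a bounded rational
function that is $O(w^{-2})$. These amplitudes have uniformly bounded variation, and $1-|\zeta|$
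vanishes like a square root at the band edges. This gives \eqref{evan}. Together with \eqref{vdc}
we get the second bound in \eqref{disp}. The third follows by $TT^*$ for constant $h$, and in
general from the embedding $V^2\subset U^8$ of \cite{HHK}.
\end{proof}

Put $L=1/\eps$. Fix a large $R$, and switch the potential off outside the trapezoid
\[
\cD=\{y:\ 0\le t\le\tau L,\ |x|\le RL-c_0t\}.
\]
By Duhamel's formula, the resulting change $\delta q$ satisfies
\[
|\delta q(y)|\ls\la\int_{t'<t}|G(y,y')|\big(|\delta q(y')|+1_{y'\notin\cD}\big)dy'.
\]
The integral operator is bounded in the supremum norm weighted by $e^{RL-|x|-c_0t}$. Hence
\begin{equation}\label{trunc}
|\delta q(y)|+|\delta p(y)|\ls e^{|x|+c_0t-RL}.
\end{equation}
From now on we study the truncated chain, and all sums and integrals containing $V$ are restricted
to $\cD$.

Let $\iota:\ell^2(\Z;\C)\to\cH$ be the real isometry that sends $\delta_x$ to
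$((\om_0^2-\Delta)^{1/2}e_{(0,\cdot)})_x$ and $\ii\delta_x$ to $f_{(0,x)}$. Its range represents the
state at time $0$, and the noise is orthogonal to it. Let $a(0)=(a^1(0),a^2(0))$ be two independent
cylindrical Gaussian vectors over $\cH$, with the bounded covariance
\[
\cC_0=T+\iota(\mathcal W_\eps-T)\iota^*.
\]
By Lemma~\ref{lin} the truncated chain is, in law, the solution of
\begin{equation}\label{aeq}
\dot a(t)=-\la\sum_xf_y\nabla V(q(y)),\qquad q(y)=\ip{e_y,a(t)},\quad p(y)=\ip{f_y,a(t)}.
\end{equation}
In particular, for $s\le t$,
\begin{equation}\label{free}
q(y)-\ip{e_y,a(s)}=-\la\int_{s<t'<t}G(y,y')\nabla V(q(y'))\,dy'=O\big(\la(1+t-s)^2\big).
\end{equation}
The law of $a$ is invariant under the symmetry group of the $m$-gon. Hence equivariant random
tensors over $\R^2$ of rank one or three have mean zero, and those of rank two have scalar mean. We
call this \emph{the symmetry}.

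\section{The effective dynamics}\label{s:eff}

We shall compare the solution with correlated copies of itself. For $\theta\in[0,1]$ let
$a_\theta(0)=\theta a(0)+\sqrt{1-\theta^2}\,a'(0)$, where $a'(0)$ is an independent copy of $a(0)$.
A subscript $\theta$ marks random variables computed from these data. Set
\[
C_\theta(y,y')=\E[q^1(y)q^1_\theta(y')].
\]
The kinetic counterpart $\bW^\theta$ of this covariance solves \eqref{kin} with $\bW_0$ and $T$ multiplied
by $\theta$. In its equation $\bb$ and $\si_i$ are those of $\bW$. The gain terms $\fn^\theta,\bn^\theta$
are computed from these $\si_i$ and from the covariance $c^\theta$ of $\bW^\theta$. Thus $\bW^1=\bW$.

\begin{lemma}\label{reg}
The function $\bW^\theta$ exists on $[0,\tau]$, and $0\le\bW^\theta\le\bW$. Uniformly in $\theta$, for
$|t-t'|+|x-x'|\le d$,
\[
|c^\theta(t,x;z)|\ls(1+|z|)^{-1/10},\qquad
\|\bW^\theta(t,x,\cdot)-\bW^\theta(t',x',\cdot)\|_{L^1(\T)}\ls(d/t)^{1/2}.
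\]
\end{lemma}

The proof is in Section~\ref{s:kin}. By Fourier inversion, $\cK_{ij}$ has bounded derivatives on the
convex cone $\{|c|\le\sqrt{\si\si'}\}$. By (V$_m$), $\E\nabla^nV_i(X)=0$ for $n<m$. Therefore
\begin{equation}\label{Kbd}
|\partial_{\si,\si'}^{\,l}\partial_c^n\cK_{ij}|\ls|c|^{m-n},\qquad 0\le n\le m,\quad l\ge0.
\end{equation}
So $\fs$ and $\fn^\theta$ are $O((1+|z|)^{-10})$, and their increments in $(t,x)$ gain the factor $(d/t)^{1/2}$.

Define uniformly bounded operators on $\cH$ by
\begin{align*}
\cB(t)h&=\sum_i\sum_{x\ge1,\,y\in\cD}\ip{h,f_{y^i}}\int e_{(y-z)^i}\,\fs_i(\eps y;dz),\\
\cN_\theta(t)h&=\sum_{i,j}\sum_{x\ge1,\,y\in\cD}\ip{h,f_{y^j}}\int f_{(y+z)^i}\,\fn^\theta_{ij}(\eps y;z)\,dz .
\end{align*}
Shifted points whose spatial coordinate is not positive are omitted. For $y\in\cD$ let $h_y$ solve
\begin{equation}\label{back}
-\dot h=\eps\cB h
\end{equation}
with $h_y(t)=e_y$. The effective covariance is
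\begin{equation}\label{flat}
C^\flat_\theta(y,y')=\theta\ip{h_{y'}(0),\cC_0h_y(0)}
+\eps\int_0^{t\wedge t'}\ip{h_{y'}(r),\cN_\theta(r)h_y(r)}\,dr .
\end{equation}

We fix the parameters
\begin{equation}\label{par}
\kappa=\tfrac1{200},\quad N=L^{10^{-7}},\quad K=N^{10},\quad \eta=N^{-1/200},\quad
\nu=2\cdot10^7,\quad m'=\lfloor m/4\rfloor .
\end{equation}
Thus $N^{2\nu}=L^4$. The constant $m_0$ is chosen so that $\eta^{m'}\le L^{-200\nu}$. The scale $N$ is
a memory time. Since mirror points are correlated, the relevant distance is
\[
d(y,y')=|t-t'|+\big||x|-|x'|\big|.
\]

\begin{lemma}\label{scat}
Uniformly in $\theta$ and in points of $\cD$,
\begin{equation}\label{decay}
|C^\flat_\theta(y,y')|\ls\big(1+\min(d(y,y'),N)\big)^{-1/64}.
\end{equation}
If $x\ge N^2$ and $|z|\le N^{3/2}$, then
\begin{equation}\label{local}
|C^\flat_\theta(y^j,(y+z)^i)-c^\theta_{ij}(\eps y;z)|\ls N^{-1/64}.
\end{equation}
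\end{lemma}

It remains to compare $C_\theta$ with $C^\flat_\theta$. Let
\[
\fe(t_*)=\sup\{|C_\theta(y,y')-C^\flat_\theta(y,y')|:\ \theta\in[0,1],\ y,y'\in\cD,\ t,t'\le t_*\}.
\]
Let $D$ be the derivative with respect to $a(0)$ in directions of $\cH^2$. The linearized flow
$J(t)=Da(t)$ solves
\[
\dot J=AJ,\qquad A(t)h=-\la\sum_xf_y\nabla^2V(q(y))\ip{e_y,h}.
\]
Define
\[
Q_k=\sup\Big|\la\int_{t\le t_*}F(q(y))\prod_{l=1}^k\ip{\phi^l_y,h_l(t)}\,dy\Big| .
\]
The supremum is over the partial derivatives $F$ of $V$ of order $k$, over $\phi^l\in\{e,f\}$, and over
$\|h_l\|_\cV\le1$. By \eqref{disp}, $Q_8\ls\la$. With norms taken on $[0,t_*]$, the good event is
\[
\cG_{t_*}(b)=\big\{\|J^{\pm1}\|_\cV\le bK,\quad Q_k\le bL^{-\kappa(k-2)}\ \text{ for }3\le k\le7\big\}.
\]
Our bootstrap hypothesis is
\begin{equation}\label{H}
\PP(\cG_{t_*}(2))\ge\tfrac12,\qquad \fe(t_*)\le\eta^2 .
\end{equation}
The next two lemmas hold uniformly in $t_*\le\tau L$.

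\begin{lemma}\label{stab}
If \eqref{H} holds, then $\PP(\cG_{t_*}(1))\ge\frac12$.
\end{lemma}

\begin{lemma}\label{coll}
If \eqref{H} holds, then $\fe(t_*)\ls N^{-1/64}$, and $\E|\ip{h,a(t)}|^2\ls\|h\|^2$ for $t\le t_*$.
\end{lemma}

Hypothesis \eqref{H} is trivial at $t_*=0$. Since $\|A\|\ls\la$ and $\|\dot a\|\ls1$, we have
$\cG_{t_*}(1)\subset\cG_{t_*+L^{-10}}(2)$ and $\fe(t_*+L^{-10})\le\fe(t_*)+L^{-1}$. Also
$N^{-1/64}\ll\eta^2$. The two lemmas therefore carry \eqref{H} forward in steps of $L^{-10}$.
\emph{Hence \eqref{H} and its consequences hold for $t_*=\tau L$.}

\section{The proof of Lemma \ref{scat}: the scattering terms}\label{s:scat}

Fix a small $\beta\ge N^{-1/4}$. Extend $\fs,\fn^\theta$ evenly across $x=0$, $t=0$ and $t=\tau$, and
mollify them in the macroscopic variables at scale $\beta^{1/8}$. By Lemma~\ref{reg} and Gronwall's
inequality, this changes $C^\flat_\theta$ by $O(\beta^{1/16})$. The same holds for the formula that gives
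$\bW^\theta$ along characteristics. So we may assume that the coefficients have Lipschitz constant
$O(\beta^{-1/8}(1+|z|)^{-10})$.

\subsubsection*{Wave packets}

Choose smooth bumps $\chi_l\ge0$ on $(0,\pi)$, of width $\beta$ and centers $k_l$, with bounded overlap.
Their supports stay at distance $\beta$ from $\{0,\pi\}$, and their sum is one outside an $O(\beta)$
neighborhood of these points. Put $v_l=v(k_l)$. Fix $y_0=(t_0,x_0)\in\cD$ with $x_0\ge0$. For $\vs=\pm$ and
$\mathsf A\in\C^3$ let
\[
P(\mathsf A)=P_l^\vs(\mathsf A)=\chi_l(k)\,\om(k)^{-1}E_{y_0}(\vs k)\,\mathsf A,\qquad
\rho(t)=\vs x_0+v_l(t-t_0).
\]
Then $\|P(\mathsf A)\|\ls\beta^{1/2}|\mathsf A|$, and
\[
e_{y_0^j}=e^o_{y_0}+\sum_l\big[P_l^+(\bO(k_l)\mathbf e_j)+P_l^-(\bI\mathbf e_j)\big]+O(\beta^{1/2}).
\]
By \eqref{ey}, $\ip{P(\mathsf A),f_{y^i}}$ is the sum of an outgoing term, concentrated near $x=\rho(t)$, and
an incoming term, concentrated near $x=-\rho(t)$. More precisely, by nonstationary phase each has $\ell^2$
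norm $O(\beta^{10})$ outside a window of half-width $w(t)=C(\beta|t-t_0|+\beta^{-2})$.

Call $t$ \emph{regular} if $|\rho(t)|>2w(t)$ and $t_0-t\ge2C\beta^{-2}$. Then only one window meets $x\ge1$.
It lies in $\cD$, at distance at least $\beta^{-2}$ from the origin. The other times have measure
$O(\beta L/v_l)$. For a $2\times2$ matrix function $\mathbf a$, with $\bO=\bO(k_l)$, set
\[
[\mathbf a](t)=\bO\,\mathbf a(\eps t,\eps\rho,k_l)\,\bO^*\ \text{ if }\rho(t)>0,\qquad
[\mathbf a](t)=\bI\,\mathbf a(\eps t,-\eps\rho,-k_l)\,\bI^*\ \text{ if }\rho(t)\le0 .
\]

At a regular time, freeze the coefficients of $\cB$ and $\cN_\theta$ at the center of the window. The relative
error is $O(\beta^{7/8})$. By \eqref{evan}, dropping the evanescent parts costs $O(\beta)$. The sum over the
window may then be extended to $\Z$ and evaluated by the identity
\[
\sum_{x\in\Z}\Big(\re\int_\T\bar g\,\ii E_y\,dk'\Big)E_y(k)
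=-\frac\ii2\Big(g(k)-e^{2\ii\om(k)t}\,\overline{g(-k)}\Big).
\]
The shifts by $z$ produce the multipliers \eqref{nb}. Finally replace $k$ by $k_l$ in these multipliers and
in $\bO$, with relative error $O(\beta/v_l)$. We obtain
\begin{equation}\label{pack}
\cB(t)P(\mathsf A)\approx P([\bb^*]\mathsf A),\qquad \cN_\theta(t)P(\mathsf A)\approx P([\bn^\theta]\mathsf A).
\end{equation}
The error is $O(\beta^{1/2}(\beta^{7/8}+\beta/v_l)|\mathsf A|)$, plus a term with the factor $e^{2\ii\om t}$.
Since $\om\ge\om_0$, one integration by parts in $t$ shows that such terms contribute $O(\eps\beta^{-3})$ below.

Let $\mathsf A=\mathsf A_l^\vs$ solve $-\dot{\mathsf A}=\eps[\bb^*]\mathsf A$, with
$\mathsf A_l^+(t_0)=\bO(k_l)\mathbf e_j$ and $\mathsf A_l^-(t_0)=\bI\mathbf e_j$. The errors, including those
from irregular times, sum to
\[
\sum_l\beta^{1/2}(\beta^{7/8}+\beta/v_l)\ls\beta^{3/8}.
\]
By \eqref{evan}, $\sum_x\ip{e^o_{y_0},f_y}^2\ls(1+|t-t_0|+x_0)^{-1}$. So $\eps\cB e^o_{y_0}$ and
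$\eps\cN_\theta e^o_{y_0}$ have time integral $O(\la)$. Gronwall's inequality now gives
\begin{equation}\label{wkb}
h_{y_0^j}(t)=e^o_{y_0}+\sum_{l,\vs}P_l^\vs(\mathsf A_l^\vs(t))+O(\beta^{3/8}).
\end{equation}

Suppose next that $t_0+x_0\ge\beta^{-3}$. Then $(\cC_0-T)e^o_{y_0}=O(\beta)$ by \eqref{evan}. If
$|\rho(0)|>2w(0)$, the freezing argument gives
\[
(\cC_0-T)P(\mathsf A)\approx P([\bW_0-T](0)\mathsf A),
\]
with the error of \eqref{pack} and no oscillating term. The remaining bumps satisfy
$|v_l-\vs x_0/t_0|\ls\beta$. They cover a set of measure $O(\beta^{1/2})$, so their packets add up to a vector
of norm $O(\beta^{1/4})$.

\subsubsection*{The covariance}

Mark with primes the objects attached to a second point $y_0'$ on side $i$. Inserting the above in
\eqref{flat}, we get
\begin{equation}\label{osc}
C^\flat_\theta(y_0^j,y_0'^{\,i})=\theta T\ip{e^o_{y_0},e^o_{y_0'}}
+\sum_{\vs,\vs'}\re\int_0^\pi\overline{E_{y_0'}(\vs'k)}E_{y_0}(\vs k)\frac{g_{\vs'\vs}(k)}{\om^2}dk+O(\beta^{1/16}),
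\end{equation}
where
\[
g_{\vs'\vs}=\sum_{l,l'}\chi_l\chi_{l'}\Big\{\theta\,\mathsf A'(0)^*\big(T+[\bW_0-T](0)\big)\mathsf A(0)
+\eps\int_0^{t_0\wedge t_0'}\mathsf A'^*[\bn^\theta]\mathsf A\,dt\Big\}.
\]
If instead $t_0'+x_0'\ge\beta^{-3}$, we let $\cC_0$ act on the primed vector, and only the first bracket changes.
In both cases $\|g_{\vs'\vs}\|_{BV}\ls\beta^{-1}$.

The bound \eqref{decay} is trivial when $d=d(y_0,y_0')$ is bounded. Otherwise take $\beta=\min(d,N)^{-1/4}$.
One of the two points satisfies $t+x\ge\beta^{-3}$. By \eqref{vdc} and \eqref{evan}, the right side of
\eqref{osc} is $O(\beta^{-1}d^{-1/3}+\beta^{1/16})$. This is \eqref{decay}.

For \eqref{local}, take $\beta=N^{-1/4}$ and $y_0'=y_0+z$. As $x_0\ge N^2$, the evanescent term and the terms
with $\vs\ne\vs'$ are $O(N^{-1/3})$. For $\vs=\vs'$ and overlapping bumps, we may replace $y_0'$ by $y_0$, and
$k_l,k_{l'}$ by $k$, inside the braces. The cost is $O(\beta^{7/8}+\beta/v_l)$. We claim that the braces then
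equal $\bW^\theta_{ij}(\eps y_0,\vs k)$.

Let $U(t)$ be the diagonal propagator of $\eps\bb$ from $t$ to $t_0$ along the characteristic. Until the backward
characteristic hits the origin, $\mathsf A$ equals $\bO U^*\mathbf e_j$ or $\bI U^*\mathbf e_j$. If it never hits,
the braces are the Duhamel formula for $\bW^\theta_{ij}$. Suppose it hits at time $t_1$. Then
$\bI^*\mathsf A(t_1)=SU(t_1)^*\mathbf e_j$, and for $t<t_1$ this vector is propagated along the incoming
characteristic. The bath component of $\mathsf A$ stays constant, and contributes
$\theta T(U(I-S^2)U^*)_{ij}(t_1)$. This is the Duhamel formula with the boundary condition of \eqref{kin}.
Summing over $\vs$ gives \eqref{local}. \qed

\section{Decorrelation of the force from the past}\label{s:chaos}

In Sections \ref{s:chaos}--\ref{s:coll} we assume \eqref{H}, take all times in $[0,t_*]$, and write
$\cG(b)=\cG_{t_*}(b)$. By \eqref{decay},
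\begin{equation}\label{Cdec}
|C_\theta(y,y')|\ls(1+d(y,y'))^{-1/64}+\eta^2 .
\end{equation}

\subsection{Derivatives of the flow}

For $w\in\cH^2$ set
\[
|w|_s=L^{-\kappa/10}\|w\|+\sup\{|Dq(y')[w]|:\ y'\in\cD,\ t'\le s\}.
\]

\begin{lemma}\label{tree}
On $\cG(4)$ we have $\|D^2a[h,w]\|_\cV\ls K^4L^{-\kappa}\|h\|\|w\|$. For $k\ge1$,
\begin{equation}\label{treeb}
\|D^{k+1}a[h,w_1,\dots,w_k]\|_{\cV[0,s]}\ls L^{-\kappa/10}K^{-3}\|h\|\prod_l|w_l|_s .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{aeq}. The derivative on the left of \eqref{treeb} is a sum, over the partitions of the
directions into $n\ge2$ blocks, of
\begin{equation}\label{duh}
-\la J(t)\int_{t'<t}J(t')^{-1}f_{y'}\nabla^{n+1}V(q(y'))\big[\ip{e_{y'},\xi_1(t')},\dots,\ip{e_{y'},\xi_n(t')}\big]dy' .
\end{equation}
Here $\xi_l$ is the derivative of $a$ along the $l$th block. To bound the $\cV$ norm of the integral, pair the
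integrand with $\sum_I1_Ih_I$, where the intervals $I$ are disjoint and $\sum\|h_I\|^2\le1$. The path
$(J^{-1})^*\sum1_Ih_I$ has $\cV$ norm $O(K)$. So \eqref{duh} has norm
$O(K^2Q_{n+1}\prod\|\xi_l\|_\cV)$ for $n\le7$. This proves the first claim. For $n>7$ we use the $L^8$ bound
for the dual path and seven blocks, and the supremum of $|\ip{e_{y'},\xi_l}|$ for the others. The factor
$Q_{n+1}$ is then replaced by $\la$.

Now argue by induction on $k$. The block containing $h$, which we always measure in $\cV$, has norm $O(K\|h\|)$.
Any other block has supremum $O(\prod|w_l|_s)$ and $\cV$ norm $O(KL^{\kappa/10}\prod|w_l|_s)$, the products being
over the block. For singletons this is the definition of $|w|_s$, and for larger blocks it is the induction
hypothesis. The total factor is $K^3L^{-\kappa}(KL^{\kappa/10})^6\le L^{-\kappa/10}K^{-3}$.
\end{proof}

Move $a(0)$ along a unit vector. While it stays in $\cG(4)$, the norms $\|J^{\pm1}\|_\cV$ change at rate
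$O(K^6L^{-\kappa})$, and $Q_k$ changes at rate $O(KQ_{k+1})=O(KL^{-\kappa(k-1)})$. So every translate of $\cG(2)$ by
a vector of norm at most $L^{\kappa/2}$ lies in $\cG(4)$. By the Gaussian isoperimetric inequality \cite{Le}, the
$r$-neighborhood in Cameron--Martin norm of a set of probability at least $1/2$ has probability at least
$1-e^{-r^2/2}$. As $\cC_0$ is bounded,
\begin{equation}\label{iso}
\PP(\cG(4)^c)\le e^{-cL^\kappa}.
\end{equation}

Outside $\cG(4)$ we use a cutoff. Take a smooth $0\le\chi_0\le1$, equal to one on $[0,1]$ and to zero beyond $2$,
and set
\[
\chi=\chi_0\Big(L^{-4}\int_0^{t_*}\big(\|J-I\|_{HS}^2+\|J^{-1}-I\|_{HS}^2\big)dt\Big).
\]
Since $\|A\|_{HS}\ls1$, we have $\chi=1$ near $\cG(4)$. On the support of $\chi$ we have $\|J^{\pm1}\|\ls L^2$. There
\eqref{duh} bounds every derivative of $a$ and of $\chi$ by a power of $L$.

\emph{From now on each function of the solution is tacitly multiplied by $\chi$}, evaluated at the corresponding
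initial data. This respects the symmetry. By \eqref{iso}, the bounds valid on $\cG(4)$ then hold in every
$L^r(\PP)$, $r<\infty$. Terms where $\chi$ is differentiated are $O(L^{-n})$ for every $n$. So are the changes in
the moments of $\ip{h,a(t)}$. We omit such errors.

\subsection{Integration by parts}

Let $X=\ip{h,a(s)}$ with $\|h\|\ls1$. It is centered by the symmetry. For $\al=1,2$ put
\[
u_\al=\cC_0\int_0^1\E\big[(DX^\al)_\theta\,\big|\,a(0)\big]d\theta,\qquad \partial_\al\Phi=D\Phi[u_\al].
\]
The Gaussian covariance identity \cite{NP} states that
\begin{equation}\label{ibp}
\E[X^\al\Phi]=\E[\partial_\al\Phi].
\end{equation}
Here $\Phi$ may also depend on $a'(0)$, which is kept fixed in $D$.

Let $Z$ be a component of $\ip{h',a(s')}$, $\|h'\|\ls1$. By Lemma~\ref{tree}, the gradient of $(DZ)_\theta[u_\al]$
with respect to $(a(0),a'(0))$ is $O(K^5L^{-\kappa})$. The Gaussian Poincar\'e inequality in $L^r$ and \eqref{ibp} give
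\begin{equation}\label{conc}
\big\|(DZ)_\theta[u_\al]-\theta^{-1}\Cov(X^\al,Z_\theta)\big\|_{L^r}\ls K^5L^{-\kappa}.
\end{equation}

As a first consequence, let $\mathbf Z$ be a vector of four such observables, of $a$ or of $a_\theta$. Let $\Sigma$
be its covariance matrix and $\phi$ its characteristic function. By \eqref{ibp} and \eqref{conc},
\[
\xi\cdot\nabla\phi=-(\xi\cdot\Sigma\xi)\phi+O(|\xi|^2L^{-\kappa/2}).
\]
Integrating along rays and inverting the Fourier transform, we get for Schwartz functions $F$
\begin{equation}\label{gauss}
\E F(\mathbf Z)=\E F(\text{centered Gaussian with covariance }\Sigma)+O(L^{-\kappa/2}).
\end{equation}

Now fix $y\in\cD$ with $t\ge N$. Put $s=t-N$, and take $X=X_y:=\ip{e_y,a(s)}$. We say that $\Phi$ has \emph{size}
$\Theta$ \emph{at $y$} if
\[
\|\partial_{\al_1}\cdots\partial_{\al_n}\Phi\|_{L^r}\ls\Theta\eta^n\qquad\text{for all }n\ge0,\ r<\infty .
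\]
Sizes multiply under products, and $\partial_\al\Phi$ has size $\Theta\eta$.

\begin{lemma}\label{size}
Let $Z=\ip{e_{y'},a_\theta(s')}$, where $y'\in\cD$, $s'\le s$ and $0\le t'-s'\le N$. Let $c=\Cov(X^1,Z^1)$. Then
$\partial_\al Z^{\al'}-c\delta_{\al\al'}$ has size $\eta$. If $d(y,y')\ge N$, then $F(Z)$ has size $1$ for every
Schwartz function $F$. In particular, this applies to $F(q(y'))$ for $t'\le s$. The operators $J(s')^{\pm1}$ have
size $K$.
\end{lemma}

\begin{proof}
Call $u_\al$ a field of order one. If $w_1,\dots,w_k$ are fields, call $D^ku_\al[w_1,\dots,w_k]$ a field, whose
order is one plus the sum of their orders. By the chain rule, $\partial_{\al_1}\cdots\partial_{\al_n}\Phi$ is a sum of
terms $D^k\Phi[w_1,\dots,w_k]$ with fields of total order $n$. Let $|w|_{s,\theta}$ be the norm $|w|_s$ computed with
$(Dq)_\theta$. We claim that a field of order $n$ satisfies
\begin{equation}\label{field}
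\sup_\theta\big\||w|_{s,\theta}\big\|_{L^r}\ls\eta^n .
\end{equation}

Let $n=1$ and $t'\le s$. By \eqref{free} and \eqref{Cdec}, $\Cov(X^1,q^1_\theta(y'))=O(\eta^2)$. By the Wiener chaos
expansion this covariance equals $\sum_{l\ge1}c_l\theta^l$, and $\sum|c_l|\ls1$ because the variances are bounded.
Taking $\theta=\eta$ gives $c_1=O(\eta)$. So the covariance divided by $\theta$ is $O(\eta)$, both for $\theta\ge\eta$
and for $\theta<\eta$. Now apply \eqref{conc}, with $r$ large, on a net of $L^3$ points $y'$. Since
$(Dq(y'))_\theta[u_\al]$ has Lipschitz constant $O(K^2)$ in $t'$, and $\|u_\al\|\ls K$, we get \eqref{field}.

For $n>1$, differentiate the formula for $u_\al$ and apply \eqref{treeb} under the conditional expectation. By
induction, $\|w\|$ is $O(L^{-\kappa/10}K^{-3}\eta^{n-1})$ in $L^r$. Hence $K\|w\|$ is $O(\eta^n)$, which implies
\eqref{field}.

By \eqref{treeb} and \eqref{field}, every term $D^kZ[w_1,\dots,w_k]$ of total order $n\ge2$ is $O(\eta^n)$. The term
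of order one is given by \eqref{conc}. This is the first assertion. If $d(y,y')\ge N$, then $c=O(\eta^2)$, so
$\partial_\al Z$ has size $\eta$, and the second assertion follows. The last one follows from \eqref{treeb},
\eqref{field} and $DJ^{-1}=-J^{-1}(DJ)J^{-1}$.
\end{proof}

\subsection{The use of the angular symmetry}

\begin{lemma}\label{chaos}
Let $F,F'$ be partial derivatives of $V_\pm$ of order at most $7$. Let $\Phi$ have size $L^{100\nu}$ at $y$, and let
$Z,c$ be as in Lemma~\ref{size}. Then
\begin{align}
|\E[F(X_y)\Phi]|&\ls L^{-100\nu},\label{ch1}\\
|\E[F(X_y)F'(Z)\Phi]|&\ls|c|^{m'}\E|\Phi|+L^{-100\nu}.\label{ch2}
\end{align}
\end{lemma}

\begin{proof}
For $\xi,\xi'\in\R^2$ with $|c||\xi||\xi'|\le1$, let
\[
\mathcal E=\exp(\ii\xi\cdot X+\ii\xi'\cdot Z+c\,\xi\cdot\xi'),\qquad \mathcal A_\Phi=\E[\mathcal E\Phi].
\]
Let $\vartheta$ be the polar angle of $\xi$. Write $\partial_\al X^{\al'}=\si\delta_{\al\al'}+\Xi_{\al\al'}$, where
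$\si$ is the variance of $X^1$, and $\partial_\al Z^{\al'}=c\delta_{\al\al'}+\Xi'_{\al\al'}$. By Lemma~\ref{size}, both
$\Xi$ and $\Xi'$ have size $\eta$. By \eqref{ibp},
\[
\partial_\vartheta\mathcal A_\Phi=\E\big[(\ii\xi^\perp\!\cdot X+c\,\xi^\perp\!\cdot\xi')\mathcal E\Phi\big]
=\E\big[\mathcal E\big(\ii\xi^\perp\!\cdot\partial\Phi-(\xi^\perp\!\cdot\Xi\xi+\xi^\perp\!\cdot\Xi'\xi')\Phi\big)\big].
\]
The term with $\si$ vanishes because $\xi^\perp\cdot\xi=0$, and the two terms with $c$ cancel.

Thus $\partial_\vartheta\mathcal A_\Phi$ is a sum of functions $\mathcal A_{\Phi'}$, with $\Phi'$ smaller in size by
the factor $\eta$. They are multiplied by polynomials of degree at most two, which shift the Fourier modes in
$\vartheta$ by at most two. Iterate this $m'$ times. We find that the projection of $\mathcal A_\Phi$ on the modes
$|n|\ge2m'$ has $L^2(d\vartheta)$ norm
\begin{equation}\label{modes}
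O\big((1+|\xi|+|\xi'|)^{2m'}L^{100\nu}\eta^{m'}\big).
\end{equation}
By (V$_m$), the Schwartz function $\hat F$ contains only modes $|n|\ge m-7$. Fourier inversion with $\xi'=0$ gives
\eqref{ch1}.

For \eqref{ch2}, insert in the Fourier representation of $F(X)F'(Z)$ the identity
\[
1=1_{|c||\xi||\xi'|\le1}\,e^{c\xi\cdot\xi'}\sum_{l<m'}\frac{(-c\,\xi\cdot\xi')^l}{l!}+O\big((|c||\xi||\xi'|)^{m'}\big).
\]
The remainder contributes $O(|c|^{m'}\E|\Phi|)$. The functions $\hat F(\xi)(\xi\cdot\xi')^l$ contain only modes
$|n|\ge m-7-m'\ge2m'$, so \eqref{modes} applies to the other terms.
\end{proof}

\section{The proof of Lemma \ref{stab}: the linearized flow}\label{s:stab}

\subsection{The norm of $J$}

Let $M=JJ^*$ and $\Psi=L+\tr(M^\nu+M^{-\nu}-2I)$. The trace is finite and nonnegative, and
\[
\dot\Psi=2\nu\tr\big(A(M^\nu-M^{-\nu})\big).
\]
The sum of any $O(L)$ eigenvalues of $M^{\pm\nu}$ is $O(\Psi)$. We show that
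\begin{equation}\label{Psi}
\E\Psi(t)\ls L .
\end{equation}
This is clear for $t\le N$. For $t>N$ put $s=t-N$ and $Z_{y'}=\ip{e_{y'},a(s)}$, so that $Z_y=X_y$. Let $\hat A(t')$
be $A(t')$ with $q(y')$ replaced by $Z_{y'}$. By \eqref{free},
\begin{gather*}
J(t)=\Big(I+\int_s^t\hat A(t')dt'+O(\la^2N^3)\Big)J(s),\\
\nabla^2V(q(y))=\nabla^2V(X_y)-\la\nabla^3V(X_y)\int_{s<t'<t}G(y,y')\nabla V(Z_{y'})dy'+O(\la^2N^4).
\end{gather*}
Insert these expansions in $\dot\Psi(t)$, and write $M=M(s)$ in what follows.

Each term of order $\la^3$ or higher is the trace of a product of $\nu$ factors $M$, or $\nu$ factors $M^{-1}$, and
of bounded operators, one of which has rank $O(L)$. By Horn's inequality for singular values \cite{Si}, these terms
are $O(\la^3N^4\Psi(s))$.

The term of order $\la$ is a sum of expressions $\la F(X_y)\ip{e_y,M^{\pm\nu}f_y}$, with component indices
suppressed. Its mean is $O(L^{-10})$ by Lemma~\ref{size} and \eqref{ch1}.

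The terms of order $\la^2$ have the form
\[
\la^2\sum_x\int_{s<t'<t}F(X_y)F'(Z_{y'})\,\Phi_{y,y'}\,dy' .
\]
Here $\Phi_{y,y'}$ is $G(y,y')\ip{e_y,M^{\pm\nu}f_y}$ or a product
$\ip{\phi_1,M^{\pm n}\phi_2}\ip{\phi_3,M^{\pm(\nu-n)}\phi_4}$. The two signs agree, $0\le n\le\nu$, and
$\phi_l\in\{e_y,f_y,e_{y'},f_{y'}\}$. Let $\mu_y$ be the sum of $\ip{\phi,(M^\nu+M^{-\nu})\phi}$ over $\phi=e_y,f_y$ in
both components. The Cauchy--Schwarz and Jensen inequalities give $|\Phi_{y,y'}|\ls\mu_y+\mu_{y'}$. Also
$\sum_x\mu_y\ls\Psi(s)$, and likewise for $y'$, because $\sum_x\phi_y\otimes\phi_y$ is bounded and has rank $O(L)$.
By \eqref{ch2} and \eqref{Cdec}, the mean of these terms is at most a constant times
\[
\la^2\sum_x\int_{s<t'<t}\big((1+d(y,y'))^{-1/64}+\eta^2\big)^{m'}\E[\mu_y+\mu_{y'}]\,dy'+L^{-10}\ls\eps\,\E\Psi(s).
\]
No power of $N$ is lost here, so Gronwall's inequality gives \eqref{Psi}.

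It follows that $\|J(t)^{\pm1}\|$ is $O(N)$ in $L^{2\nu}(\PP)$. By Markov's inequality at integer times,
$\sup_t\|J^{\pm1}\|\ls N$ with probability $1-o(1)$.

\subsection{A martingale inequality}

Let $\|\cdot\|_{2\nu}$ be the Schatten norm, and $|||Y|||=(\E\|Y\|_{2\nu}^{2\nu})^{1/2\nu}$.

\begin{lemma}\label{burk}
Let $I$ be a time interval and let $F$ be as in Lemma~\ref{chaos}. Let $M_y$ be random operators between two Hilbert
spaces. Assume that $M_y$ has size $L^{10}$, in Schatten norm, at all points with time at least $\max(t,N)$. Assume
also that $\|\sum_xb_xM_y\|_{2\nu}\le\mu(t)\sup_x|b_x|$ for all $b$. Then
\[
\Big|\Big|\Big|\la\int_{t\in I}F(q(y))M_y\,dy\Big|\Big|\Big|\ls N^2\mathfrak m+L^{-10},\qquad
\mathfrak m^2=\la^2\int_I\|\mu(t)\|^2_{L^{2\nu}}dt .
\]
\end{lemma}

\begin{proof}
The times $t\le N$ contribute $O(N^{1/2}\mathfrak m)$, so we discard them. Let $Y(t)$ be the integral up to time $t$.
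Put $\mathcal Y=\sup_t|||Y(t)|||$ and $\Pi(Y)=\tr(Y^*Y)^\nu$. Then
\[
\frac d{dt}\E\Pi(Y)=\la\E\sum_xF(q(y))\,\Pi'(Y(t))[M_y].
\]
Replace $q(y)$ by $X_y$, and $Y(t)$ by $Y(t-N)$. By Lemma~\ref{size}, $\Pi'(Y(t-N))[M_y]$ has size $L^{100\nu}$ at $y$.
So \eqref{ch1} applies to the resulting expression. The errors are controlled by \eqref{free}, by
$\|Y(t)-Y(t-N)\|_{2\nu}\ls\la\int_{I\cap[t-N,t]}\mu$, and by H\"older's inequality. Integrating in $t$ and using
$\la^2|I|\ls1$, we get
\[
\mathcal Y^{2\nu}\ls L^{-50\nu}+N^2\mathfrak m\,\mathcal Y^{2\nu-1}+N\mathfrak m^2\mathcal Y^{2\nu-2}.\qedhere
\]
\end{proof}

Apply the lemma with $M_y=(f_y\otimes e_y)J((t-N)_+)$. Then $\mu\ls L^{1/2\nu}\|J\|$, which is $O(N^2)$ in $L^{2\nu}$.
Removing the delay in $J$ costs $O(\la^2N|I|\sup\|J\|)$. Take a union bound over the $O(L)$ dyadic intervals of length
at least one, intersected with $[0,t_*]$. With probability $1-o(1)$, the increment of $J$ on each of them is
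$O(N^5\la|I|^{1/2})$. On intervals of length less than one this bound follows from $\|A\|\ls\la$. By dyadic
decomposition it holds for all intervals. Hence $\|J\|_\cV\ls N^5$ and $\|J^{-1}\|_\cV\ls N^7$, and both norms are
below $K$.

\subsection{The multilinear forms}

Fix $3\le k\le7$. In this subsection $N^C$ denotes an absolute power of $N$, at most $N^{20}$. Let $Q_k(I)$ be
defined like $Q_k$, but with $t\in I$ and constant unit vectors $h_l$. We claim that, with probability $1-o(1)$, all the
dyadic intervals above satisfy
\begin{equation}\label{QI}
Q_k(I)\ls N^C\la(1+|I|)^{1/3}.
\end{equation}

Put $b(y)=\prod_{l\ge2}\ip{\phi^l_y,h_l}$. The square of the supremum over $h_1$ is
\[
\la^2\iint_{t,t'\in I}F(q(y))F(q(y'))\ip{\phi^1_y,\phi^1_{y'}}b(y)b(y')\,dy\,dy' .
\]
Interpolation between the $L^2$ and $L^8$ bounds in \eqref{disp} gives
\begin{equation}\label{L4}
\|\ip{\phi_y,h(t)}\|_{L^4(I\times\Z)}\ls|I|^{1/6}\|h\|_\cV .
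\end{equation}
So the region $|t-t'|\le N$ contributes $O(\la^2N\|b\|_{L^2}^2)=O(\la^2N|I|^{2/3})$.

For the rest, let $P_y:\cH^{\otimes(k-2)}\to\cH$ be the rank one operator
$\phi^2_y\ip{\phi_y^3\otimes\dots\otimes\phi_y^k,\cdot\,}$. The remaining region gives twice a matrix element, between
the unit vectors $h_2^{\otimes2}$ and $(h_3\otimes\dots\otimes h_k)^{\otimes2}$, of
\[
Y=\la\int_{t\in I}F(q(y))\,B_y\otimes P_y\,dy,\qquad
B_y=\la\int_{t'\in I,\ t'<t-N}F(q(y'))\ip{\phi^1_y,\phi^1_{y'}}P_{y'}\,dy' .
\]
At a fixed time the families $\phi_y^l$, and their tensor products, have bounded Gram matrices. So Lemma~\ref{burk}
applies to $B_y$ with $\mu(t')\ls N(1+|t-t'|)^{-1/3}$. It gives $|||B_y|||\ls N^C\la(1+|I|)^{1/6}$. The lemma then
applies to $Y$, with $\mu(t)\ls(\sum_x\|B_y\|_{2\nu}^{2\nu})^{1/2\nu}$. It gives
$|||Y|||\ls N^C\la^2(1+|I|)^{2/3}$. A union bound proves \eqref{QI}.

Now let $\|h_l\|_\cV\le1$. Let $h_l^{(n)}$ be $h_l$ frozen at the left endpoints of the dyadic intervals of length
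$2^n$. Choose $n_0$ with $2^{n_0}$ of order $L^{1/4}$. The difference $h_l-h_l^{(n_0)}$ has norm $O(2^{n_0/2})$ in
$L^2(dt;\cH)$. By \eqref{L4}, replacing each $h_l$ by $h_l^{(n_0)}$ changes the form by
\[
O(\la2^{n_0/2}L^{1/3})=O(L^{-1/24}).
\]
The difference $h_l^{(n)}-h_l^{(n+1)}$ is constant on each of $O(L2^{-n})$ intervals, and the squares of these constants
have bounded sum. By \eqref{QI}, passing from level $n$ to level $n+1$ costs
\[
O\big(N^C\la2^{n/3}(L2^{-n})^{1/2}\big)=O(N^C2^{-n/6}).
\]
At the top level the paths are constant. Summing over $n\ge n_0$ gives $Q_k\ls N^CL^{-1/24}$, which is below
$L^{-5\kappa}$. Thus $\PP(\cG(1))=1-o(1)$. \qed

\section{The proof of Lemma \ref{coll}: the collision terms}\label{s:coll}

Let
\[
\Lambda=\sup\{\|\ip{h,a(t)}\|_{L^2}:\ \|h\|\le1,\ t\le t_*\},\qquad \fr(t)=N^{-1/64}+\eps\int_0^t\fe(r)dr .
\]
Then $\Lambda<\infty$ and $\fr\ls\eta^2$. For a solution $h$ of \eqref{back} on $[0,t_0]$ with $\|h(t_0)\|\ls1$, set
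\[
\cM(h)=-\la\int_{N<t<t_0}\ip{h(t),f_y}\nabla V(X_y)\,dy .
\]
We shall prove that
\begin{equation}\label{lang}
\big\|\ip{h(t_0),a(t_0)}-\ip{h(0),a(0)}-\cM(h)\big\|_{L^2}\ls(1+\Lambda)\fr(t_0).
\end{equation}
For a second solution $h'$ on $[0,t_0']$ we shall prove that
\begin{equation}\label{noise}
\E[\cM^1(h)\cM^1_\theta(h')]=\eps\int_0^{t_0\wedge t_0'}\ip{h',\cN_\theta h}\,dt+O(\fr(t_0\vee t_0')).
\end{equation}

These two estimates imply the lemma. Indeed, \eqref{noise} gives $\|\cM(h)\|_{L^2}\ls1$. By \eqref{lang},
$\Lambda\ls1+\eta^2\Lambda$, so $\Lambda\ls1$. The variable $\ip{h'(0),a_\theta(0)}$ has size $L$ at every point, by
the bounds on $\|w\|$ in the proof of Lemma~\ref{size}. By \eqref{ch1}, its covariance with $\cM(h)$ is $O(L^{-10})$. The
same holds with the two copies exchanged. Taking $h=h_y$ and $h'=h_{y'}$, we get $\fe(t)\ls\fr(t)$. Gronwall's
inequality gives $\fe(t_*)\ls N^{-1/64}$.

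Call $y\in\cD$ \emph{interior} if $t\ge N^2$, $|x|\ge2N^2$, and $y$ is at distance at least $N^2$ from the lateral sides
of $\cD$. The other points form a set $\cD'$ of measure $O(LN^2)$. By H\"older's inequality and the $L^8$ bound,
\begin{equation}\label{strip}
\eps\int\|1_{\cD'}\ip{h(t),f_y}\|_{\ell^2_x}dt\ls\eps L^{1/2}(LN^2)^{3/8}\le L^{-1/9}.
\end{equation}
Let $y^j$ be interior and $|z|\le N^{3/2}$, with both times at most $t_1$. By \eqref{local} and Lemma~\ref{reg}, the
variances of $q^1(y^j)$ and $q^1_\theta((y+z)^i)$, and their covariance, are
\begin{equation}\label{true}
\si_j(\eps y),\quad\si_i(\eps y),\quad c^\theta_{ij}(\eps y;z),\qquad\text{up to }O(\fe(t_1)+N^{-1/64}).
\end{equation}
By \eqref{Kbd}, the resulting error in the derivatives of $\cK_{ij}$ that appear in \eqref{ns} is
\begin{equation}\label{coef}
O\Big((\fe(t_1)+N^{-1/64})\big((1+|z|)^{-1/10}+\eta^2\big)^{m-3}\Big).
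\end{equation}
Its integral over $|z|\le N^{3/2}$ is $O(\fe(t_1)+N^{-1/64})$.

\subsection{The gain term}

The left side of \eqref{noise} is
\[
\eps\iint\ip{h(t),f_y}\ip{h'(t'),f_{y'}}\,\E\big[\nabla_1V(X_y)\,\nabla_1V((X_{y'})_\theta)\big]\,dy\,dy' .
\]
If $d(y,y')\ge N$, apply Lemma~\ref{size} and \eqref{ch1} at the later of the two points. These pairs contribute
$O(L^{-10})$. Among the other pairs, \eqref{strip} lets us discard those with $y\in\cD'$. Those with $t$ within $N$ of
$t_0\wedge t_0'$ contribute $O(\eps N^3)$.

The remaining pairs have the form $y^j,(y+z)^i$ with $|z|\le N$. By \eqref{gauss}, \eqref{free} and \eqref{true}, the
expectation equals $\fn^\theta_{ij}(\eps y;z)$, up to \eqref{coef} and $O(L^{-\kappa/2})$. Also $h'(t')=h'(t)+O(\eps N)$,
and the part $|z|\ge N$ of $\cN_\theta$ has norm $O(N^{-1})$. For each $z$ we sum the errors over $x$ by the
Cauchy--Schwarz inequality and \eqref{disp}. This gives \eqref{noise}.

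\subsection{The loss term}

By \eqref{aeq} and \eqref{back},
\[
\frac d{dt}\ip{h,a}=-\eps\ip{\cB h,a}-\la\sum_x\ip{h,f_y}\nabla V(q(y)).
\]
All the error terms below are centered, by the symmetry. We bound them in $L^2$ by the Poincar\'e inequality. For this
note that a unit variation of $a(0)$ changes $q(t,\cdot)$ by $O(K)$ in $\ell^2$. It changes the difference in
\eqref{free} by $O(\la(t-s)K)$ in $\ell^2$. In particular, the times $t\le N$ contribute $O(\la NK)$.

For $t>N$, Taylor's formula and \eqref{free} give
\[
-\nabla V(q(y))=-\nabla V(X_y)+\la\int_{t-N<t'<t}G(y,y')\nabla^2V(q(y))\nabla V(q(y'))\,dy'+\varrho_y .
\]
The variation of $\varrho$ is $O(\la^2N^4K)$ in $\ell^2_x$, so $\varrho$ contributes $O(\la N^4K)$. The first term
gives $\cM(h)$.

For the middle term, cut $[N,t_0]$ into intervals $I$ of length $\ell=K^{30}$, the last one possibly shorter. On $I$
replace each $q(y')$ by $Z_{y'}=\ip{e_{y'},a(s_I)}$, where $s_I=\min I-N$. The total cost is $O(\la\ell^2N^2K)$. What is
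left is $\eps\sum_IY_I$, where
\[
Y_I=\int_{t\in I}\int_{t-N<t'<t}\ip{h(t),f_y}G(y,y')\nabla^2V(Z_y)\nabla V(Z_{y'})\,dy'dy .
\]

We show that $Y_I$ is almost linear. Let $\nabla_I$ denote differentiation with respect to $a(s_I)$. By the symmetry,
$\E Y_I=0$ and $\E\nabla_I^2Y_I=0$. Three applications of the Poincar\'e inequality give
\[
\big\|Y_I-(\E\nabla_IY_I)a(s_I)\big\|_{L^2}\ls K^3\sup\|\nabla_I^3Y_I\|_{HS}.
\]
Fix the offset $z=y-y'$, and note that $\int\sup_y|G(y,y-z)|dz\ls N^2$ over $0<z_0<N$. For each offset the third
derivative is a sum of tensors
\[
\int_{t\in I}b(y)\,e_{y-z^1}\otimes e_{y-z^2}\otimes e_{y-z^3}\,dy,\qquad z^l\in\{0,z\},\quad |b(y)|\ls|\ip{h,f_y}| .
\]
The squared norm of such a tensor contains three scalar products. Bound one by the dispersive estimate in \eqref{disp},
and sum the other two over $x$ by the first estimate there. Schur's test bounds the squared norm by
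$\iint_{I\times I}(1+|t-t'|)^{-1/3}\ls\ell^{5/3}$. So replacing every $Y_I$ by its linear part costs
$O(K^3N^2\ell^{-1/6})=O(N^{-1})$. In the linear part we may also replace $a(s_I)$ by $a(t)$, at a cost $O(\la\ell N^2K)$.

The middle term has now become $\eps\int\ip{\tilde\cB(t)h,a(t)}dt$, where
\[
\tilde\cB(t)h=\sum_x\ip{h,f_y}\int_{t-N<t'<t}G(y,y')\big(l_1e_y+l_2e_{y'}\big)dy' .
\]
Here $l_1$ and $l_2$ are the mean Jacobians of $\nabla^2V(Z_y)\nabla V(Z_{y'})$ with respect to $Z_y$ and $Z_{y'}$. They are
bounded, and scalar by the symmetry.

For interior $y$, finite propagation speed lets us keep only $|y-y'|\le N^{3/2}$ and replace $G$ by $G_0$, with an
exponentially small error. For Gaussian $X,X'$ we have
\[
\E[\nabla\Delta V(X)\cdot\nabla V(X')]=2\partial_\si\partial_c\cK,\qquad
\E[\nabla^2V(X):\nabla^2V(X')]=\partial_c^2\cK,
\]
where $\Delta$ now denotes the Laplacian of $\R^2$. So \eqref{gauss} and \eqref{true} give
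$l_1=\partial_\si\partial_c\cK_{ii}$ and $l_2=\frac12\partial_c^2\cK_{ii}$, up to \eqref{coef} and $O(L^{-\kappa/2})$. These
are the coefficients of $\cB$. Using \eqref{strip} on $\cD'$, we conclude that
\[
\eps\int_N^{t_0}\|(\tilde\cB-\cB)h\|\,dt\ls\fr(t_0).
\]
This proves \eqref{lang}. \qed

\section{End of proof of Theorem \ref{main}}\label{s:end}

Choose $R$ so that $R-c_0\tau-1$ exceeds all the values of $|x|$ in the statement, including those in the support of
$\varphi$. By \eqref{trunc} it suffices to treat the truncated chain. By Section~\ref{s:eff}, $\fe(\tau L)\ls N^{-1/64}$ and
$\Lambda\ls1$. Then \eqref{covlim} follows from \eqref{local} and Lemma~\ref{reg}. The same argument covers $t=\tau$ when
$z_0\le0$.

Away from the origin $\partial_t^2e_y$ is bounded in $\cH$. Hence $p(y)$ differs from the backward difference quotient of $q$
with step $b\le1$ by $O(b+\la/b)$ in $L^2$. Let $\eps\to0$ and then $b\to0$. We see that \eqref{covlim} may be differentiated
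in either time. For $0<t\le\tau$, $x\ne0$ and $n\in\Z$ this gives
\[
\E\big[\psi_{x_\eps+n}(t/\eps)\cdot\bar\psi_{x_\eps}(t/\eps)\big]\to4\int_\T W(t,x,k)e^{\ii kn}dk .
\]
At $t=0$ this holds by assumption. The left side is bounded, since $\Lambda\ls1$. By dominated convergence,
$\E\ip{\varphi,W_\eps(t)}$ has the stated limit.

Finally, for real $\varphi$ we have $\ip{\varphi,W_\eps(t)}=\eps\ip{a,\mathcal Pa}$, with $a=a(t/\eps)$ and a symmetric operator
$\mathcal P$ satisfying $\|\mathcal P\|_{HS}^2\ls L$. By the Poincar\'e inequality its variance is at most a constant times
\[
\eps^2K^2\,\E\|\mathcal Pa\|^2\ls\eps K^2\to0 .
\]
This proves \eqref{lln}. \qed

\section{The properties of the kinetic system}\label{s:kin}

\subsubsection*{Existence and uniqueness}

For bounded $\bW$, \eqref{vdc} gives $c\in L^8(dz)$. By \eqref{Kbd}, the integrals in \eqref{ns} and \eqref{nb} converge
absolutely. On bounded sets of $L^\infty$, the maps $\bW\mapsto\bb,\bn$ are Lipschitz from $L^1(\T)$ to $L^\infty(\T)$.

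The Hermite expansion reads
\[
\cK_{ij}=\sum_n\frac{c^n}{n!}\,\E\nabla^nV_i(X)\cdot\E\nabla^nV_j(X').
\]
Its coefficients are nonnegative matrices in $(i,j)$. For $\bW\ge0$ the matrix function $c(z)$ is positive definite. By the
Schur product theorem and Bochner's theorem, $\bn\ge0$. For fixed $\si_i$, the same argument shows that $\bn$ increases with
$\bW$ in the matrix order.

The linear problem \eqref{kin} with given $\bb$ preserves this order. So Picard iteration gives local existence, and Gronwall's
inequality gives uniqueness and continuous dependence. For $\bW=TI$ we have $c_{+-}=0$ and $\partial_{z_0}c_{ii}=-TG_0$. An
integration by parts in $z_0$ gives $\bn=-T(\bb+\bb^*)$. Thus $TI$ is a stationary solution, and nearby data have arbitrarily
long lifespans.

\subsubsection*{Proof of Lemma \ref{reg}}

The Picard iterates for $\bW^\theta$, started from zero, increase and stay below $\bW$. They converge by the Lipschitz bound.
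All suprema below include $\theta$.

Let $\mu(t,d)$ be the supremum of $\|\bW^\theta(t,x,\cdot)-\bW^\theta(t,x',\cdot)\|_{L^1}$ over $|x-x'|\le d$. The two backward
characteristics stay within distance $d$ of each other. They have the same direction except during a time $d/|v|$. If exactly
one of them reaches the origin, then $|x-v(k)t|\le d$. Such $k$ have measure $O((d/t)^{1/2})$. Also
$\int\min(1,d/|v|)dk\ls d^{1/2}$. Hence
\[
\mu(t,d)\ls(d/t)^{1/2}+\int_0^t\mu(r,d)dr,
\]
and therefore $\mu(t,d)\ls(d/t)^{1/2}$. The coefficients $\bb,\bn^\theta$ inherit this modulus of continuity in $x$. Repeating
the comparison for the characteristics from $(t,x)$ and $(t',x')$ gives the second estimate of the lemma.

Let $\Gamma(t,\rho)$ be the supremum of $|c^\theta(r,x;z)|$ over $r\le t$, $x>0$ and $|z|\ge\rho$. By \eqref{Kbd} and the $L^8$
bound, changing $k$ by at most $d$ changes $\bb$ and $\bn^\theta$ by $O(d\rho+\Gamma(t,\rho)^{m-10})$. Compare the
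characteristics with wave numbers $k$ and $k+d'$, $|d'|\le d$, as above. We find that the $L^1(\T)$ modulus of continuity of
$\bW^\theta(t,x,\cdot)$ at scale $d$ is
\[
O\Big(d^{1/2}+d\rho+\int_0^t\Gamma(r,\rho)^{m-10}dr\Big).
\]
Mollify $\bW^\theta$ in $k$ at scale $d=\rho^{-2}$ and apply \eqref{vdc}. This gives
\begin{equation}\label{rec}
\Gamma(t,\rho^9)\ls\rho^{-1}+\int_0^t\Gamma(r,\rho)^{m-10}dr .
\end{equation}
Since $\Gamma$ is bounded, $n$ iterations give $\limsup_{\rho\to\infty}\Gamma(\tau,\rho)\ls(C\tau)^n/n!$. So
$\Gamma(\rho):=\Gamma(\tau,\rho)$ tends to zero. For $\rho\ge\rho_0$ large, \eqref{rec} then yields
\[
\Gamma(\rho^9)\le\tfrac12\rho^{-9/10}+\tfrac12\Gamma(\rho)^{18}.
\]
On $[\rho_0,\rho_0^9]$ we have $\Gamma(\rho)\le\rho^{-b}$ for some $b>0$. Each step $\rho\mapsto\rho^9$ replaces $b$ by
$\min(2b,1/10)$. Hence $\Gamma(\rho)\ls\rho^{-1/10}$. \qed

\subsubsection*{Proof of Theorem \ref{bc}}

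(a) The law of $(X,X')$ is invariant under simultaneous rotations, so $\cK_{+-}=0$ and $\bn_{+-}=0$. Along an incoming
characteristic, $Y$ solves a homogeneous linear equation with zero initial value. So it vanishes there.

(b) By uniqueness, $\bW$ is invariant under the exchange of the two sides. Thus $\bW_{++}=\bW_{--}=W$, the function $Y$ is real,
and $|Y|\le W$. By \eqref{S},
\begin{gather*}
\partial_tY+v\partial_xY=2(\re\bb_{++})Y+\bn_{+-},\\
Y(t,0,k)=(1-\fg)Y(t,0,-k)+\fg\big(T-W(t,0,-k)\big),\qquad 0<k<\pi .
\end{gather*}
For small $t$ we have $W(t,0,-k)=T_0+O(t)<T$. Let $Y^\pm$ be the positive and negative parts of $Y$. The gain term computed from
$Y^+$ is nonnegative, and it differs from $\bn_{+-}$ by $O(\|Y^-\|_\infty)$. Gronwall's inequality gives $Y^-=0$. The boundary
condition then gives $Y(t,x,k)>0$ whenever $0<x<v(k)t$.

Fix $(t,x)$ with $0<x<t\max v$. Then $\si>0$, and $c_{+-}$ is the Fourier transform of a nonzero, symmetric, nonnegative measure
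$\varpi$ with compact support in $\R\times\T$. For $n\ge8$ the convolution power $\varpi^{*n}$ has a continuous density, because
$c_{+-}^n$ is integrable. The density of $\varpi^{*8}$ at the origin is a positive multiple of $\int c_{+-}^8dz$, so it is positive
near the origin. Hence the density of $\varpi^{*n}$ is positive on any given compact set once $n$ is large.

Up to a positive constant, $\bn_{+-}(k)$ is the value at $(\om(k),k)$ of the density of $\sum_nna_n(\si)\varpi^{*(n-1)}$.
Infinitely many $a_n(\si)$ are positive, since $V$ is not a polynomial. So $\bn_{+-}(t,x,k)>0$ for every $k$. Every incoming
characteristic that ends at $(t,0)$ crosses this region. Therefore $Y(t,0,-k)>0$. \qed

\begin{thebibliography}{99}\small
\bibitem{ACG} I. Ampatzoglou, C. Collot, P. Germain, Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting, Amer. J. Math. 147 (2025).
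\bibitem{BOS} G. Basile, S. Olla, H. Spohn, Energy transport in stochastically perturbed lattice dynamics, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).
\bibitem{DH1} Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023).
\bibitem{DH2} Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.
\bibitem{GLM} P. Germain, J. La, A. Menegaki, A review on the kinetic theory of oscillator chains, arXiv:2606.01358.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HSZ} Z. Hani, J. Shatah, H. Zhu, Inhomogeneous turbulence for the Wick nonlinear Schr\"odinger equation, Comm. Pure Appl. Math. 77 (2024).
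\bibitem{HRST} A. Hannani, M. Rosenzweig, G. Staffilani, M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation: generalization for the inhomogeneous kinetic limit, preprint (2022).
\bibitem{HSS} S. Hopkins, J. Shi, D. Steurer, Tensor principal component analysis via sum-of-squares proofs, Proc. COLT (2015).
\bibitem{KO} T. Komorowski, S. Olla, Kinetic limit for a chain of harmonic oscillators with a point Langevin thermostat, J. Funct. Anal. 279 (2020).
\bibitem{KO2} T. Komorowski, S. Olla, Asymptotic scattering by Poissonian thermostats, arXiv:2101.04360.
\bibitem{KO3} T. Komorowski, S. Olla, Thermal boundary conditions in fractional superdiffusion of energy, arXiv:2505.06952.
\bibitem{KORS} T. Komorowski, S. Olla, L. Ryzhik, H. Spohn, High frequency limit for a chain of harmonic oscillators with a point Langevin thermostat, Arch. Ration. Mech. Anal. 237 (2020); arXiv:1806.02089.
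\bibitem{Le} M. Ledoux, Isoperimetry and Gaussian analysis, Lecture Notes in Math. 1648, Springer, 1996.
\bibitem{LS} J. Lukkarinen, H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, Invent. Math. 183 (2011).
\bibitem{NP} I. Nourdin, G. Peccati, Normal Approximations with Malliavin Calculus, Cambridge Univ. Press, 2012.
\bibitem{Si} B. Simon, Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{Sp} H. Spohn, The phonon Boltzmann equation, properties and link to weakly anharmonic lattice dynamics, J. Stat. Phys. 124 (2006).
\bibitem{VW} K. Vassilev, B. Wu, Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system, arXiv:2605.19308.
\end{thebibliography}
\end{document}
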